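\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}

\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\diam}{diam}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cl}[1]{\mathcal{#1}}

\begin{document}

\title{Uniqueness and multiplicity in semisimple Lie groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a measure of positive dimension on a simple Lie group is a
Rajchman measure precisely when it vanishes on the cosets of all proper
closed subgroups, and prove a version of this result for semisimple groups.
It follows that every closed set of uniqueness in a simple Lie group is
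covered by countably many such cosets and a set of Hausdorff dimension zero.
We also determine the largest dimension of a set of uniqueness, and prove the
spectral gap conjecture for all measures not carried by a set of dimension zero.
\end{abstract}

\maketitle

\section{Introduction}

On the circle, whether a closed set is a set of uniqueness is a question of
arithmetic rather than of size. There are sets of uniqueness of Hausdorff
dimension one, and the symmetric Cantor set of ratio $\xi$ is a set of
uniqueness exactly when $1/\xi$ is a Pisot number (see \cite{kl}).
M. Bo\.{z}ejko \cite{boz} carried the notion over to a locally compact group
$G$, by asking that the set support no non-zero element of the reduced
C*-algebra $C_r^*(G)$. V. S. Shulman, I. G. Todorov and L. Turowska \cite{stt},
and then Todorov and Turowska \cite{tt}, showed that this is equivalent to the
absence of compact operators from a certain masa-bimodule, and that it is
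stable under a number of operations. Their results provide sets of uniqueness
in non-commutative groups, for instance the cosets of proper closed subgroups
of a connected group, but do not say what other examples there are.

In this paper we answer that question for simple Lie groups, up to sets of
Hausdorff dimension zero: there are no other examples. Every closed set of
uniqueness is covered by countably many cosets and a set of dimension zero.
In $SU(2) = S^3$, for instance, it lies in countably many great circles apart
from such a set, so that its dimension is at most one. The result comes from a
characterisation of Rajchman measures. If a measure vanishes on sets of
dimension zero, then it defines an element of $C_r^*(G)$ if and only if it
vanishes on all cosets of proper closed subgroups.

Fourier decay of this kind is classical for continuous central measures on
compact simple groups \cite{rag}, and for densities on analytic submanifolds
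that generate the group \cite{rs}. The work closest to ours is that begun by
J. Bourgain and A. Gamburd \cite{bg} and continued in \cite{bds,bisg,hds}. It
rests on the discretised sum-product theorem \cite{bour}, and estimates
convolution operators when the $\delta$-neighbourhood of each coset has mass
at most a power of $\delta$. By the same methods, E. Lindenstrauss and
N. de Saxc\'e \cite{lds} and de Saxc\'e \cite{sax} proved that a dense Borel
subgroup of a simple Lie group has zero or full dimension. Our condition on
cosets involves no rate, and is necessary as well as sufficient. The proof
uses no sum-product or product theorem, but it does borrow several ideas.
Pigeonholing to a uniform tree goes back to Bourgain \cite{bour}, generic
elements are inserted between the factors of a product in \cite{sax}, and
reaching small scales by commutators is familiar from the Solovay--Kitaev
algorithm. Our last step is a martingale form of Dolgopyat's method, as applied
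to bilinear oscillatory integrals by S. Dyatlov and L. Jin \cite{dj}.

The paper is arranged as follows. Section \ref{s_prel} collects the background.
In Section \ref{s_raj} we prove the characterisation of Rajchman measures, for
semisimple groups and for the full group C*-algebra (Theorem \ref{th_main}).
In Section \ref{s_app} we deduce the description of sets of uniqueness
(Theorem \ref{th_sets}), its consequence for the ideals of uniqueness of
\cite{tt}, and the sharp bound on dimension (Corollary \ref{c_dim}). We then
turn to the conjecture that a probability measure whose support generates a
dense subgroup of a compact simple Lie group has a spectral gap
\cite{gjs,bds}, and prove it for every measure that is not carried by a set
of dimension zero (Theorem \ref{th_gap}). We do not know whether the exception
for dimension zero can be removed from our results. Proposition \ref{p_sharp}
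shows that removing it would prove that conjecture in full.

\section{Preliminaries}\label{s_prel}

Throughout, $G$ is a connected semisimple Lie group of dimension $d$, and
$\g = \g_1\oplus\dots\oplus\g_r$ is the decomposition of its Lie algebra into
simple ideals. We call $G$ simple if $r=1$. We fix an inner product making the
$\g_i$ orthogonal, and give $G$ the associated left invariant metric. The
components of $X\in\g$ are denoted by $X_i$, and $\Ad_i(g)$ is the restriction
of $\Ad(g)$ to $\g_i$. Since $G$ is locally a direct product and $\mathrm{ad}$
is injective, there is a ball $\Omega\subseteq\g$ centred at $0$, on which
$\exp$ is a chart, such that for $X,Y\in\Omega$ and every $i$,
\begin{gather}
|\log(e^{-X-Y}e^Xe^Y)_i| \leq C|X_i||Y_i|, \label{eq_bch}\\
|\log(e^{-X}e^{Y})_i| \asymp |X_i-Y_i| \asymp \|\Ad_i(e^X)-\Ad_i(e^Y)\|.
\label{eq_lip}
\end{gather}
Here and below $C$ is a constant that may change from line to line. By a
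\emph{coset} we always mean a coset of a proper closed subgroup of $G$. The
class of cosets is invariant under translations and inversion.

For a continuous unitary representation $\pi$ and a finite measure $\mu$, put
$\pi(\mu)=\int\pi(g)\,d\mu(g)$. The image of $\mu$ under inversion is
$\check\mu$, and $\lambda$ is the left regular representation. The Fourier
algebra $A(G)$ acts on $\lambda(G)''$, with $u\cdot\lambda(\mu)=\lambda(u\mu)$,
and this action preserves $C_r^*(G)$; see \cite{eym} for this and for supports
of operators. A closed set is a \emph{set of uniqueness} if it supports no
non-zero element of $C_r^*(G)$. A measure $\mu$ is \emph{Rajchman} if
$\lambda(\mu)\in C_r^*(G)$; for compact $G$ this means that $\lambda(\mu)$ is a
compact operator. A closed set is an \emph{$M_0$-set} if it carries a non-zero
Rajchman measure, and a \emph{$U_0$-set} otherwise. Thus sets of uniqueness are
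$U_0$-sets. Every coset is a set of uniqueness \cite[Corollary 5.10]{stt}.

A finite positive measure $\nu$ on a Euclidean space or on $G$ has
\emph{positive dimension} if it vanishes on all Borel sets of Hausdorff
dimension zero. In that case
\begin{equation}\label{eq_loc}
\liminf_{\delta\to0}\frac{\log\nu(B(x,\delta))}{\log\delta}>0
\quad\text{for $\nu$-almost every } x
\end{equation}
\cite[Chapter 10]{fal}. By Frostman's lemma \cite[Chapter 8]{mat}, a Borel set
of dimension greater than $s>0$ carries a probability measure $\nu$ with
$\nu(B(x,\delta))\leq C\delta^s$.

Let $\pi$ act on $H_\pi$, let $G_i$ be the analytic subgroup with Lie algebra
$\g_i$, and let $(Y_{ik})_k$ be an orthonormal basis of $\g_i$. We use the
following results of E. Nelson \cite{nel}. The operator
$1-\sum_k d\pi(Y_{ik})^2$ is essentially selfadjoint on the smooth vectors for
$G_i$. If its closure is written $D_i^2$ with $D_i\geq1$, then these smooth
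vectors are the elements of $\bigcap_m\mathrm{dom}\,D_i^m$, and they satisfy
\begin{equation}\label{eq_nel}
\|d\pi(Y_{ik})^4f\|\leq C\|D_i^4f\|.
\end{equation}
The spectral projections of $D_i$ belong to $\pi(G_i)''$, so they commute with
those of $D_j$. Since $\|D_if\|^2=\|f\|^2+\sum_k\|d\pi(Y_{ik})f\|^2$, we have
\begin{equation}\label{eq_sob}
\|\pi(e^{X_i})f-f\|\leq|X_i|\,\|D_if\|,\qquad \|D_i\pi(g)f\|\leq C\|D_if\|,
\end{equation}
where $C$ is uniform for $g$ in a compact set. For
$\mathbf m\in\mathbb Z^r$ let $|\mathbf m|=\max_i|m_i|$ and
$P_{\mathbf m}=\prod_i\chi_{[2^{m_i},2^{m_i+1})}(D_i)$. These projections are
mutually orthogonal and sum to $1$. By \eqref{eq_sob} and by taking adjoints,
\begin{equation}\label{eq_off}
\|P_{\mathbf m'}\pi(g)P_{\mathbf m}\|\leq C2^{-|\mathbf m-\mathbf m'|}
\end{equation}
uniformly for $g$ in a compact set.

\section{Rajchman measures}\label{s_raj}

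\begin{definition}
A finite positive measure on $G$ is \emph{strongly continuous} if it vanishes
on every coset.
\end{definition}

\begin{theorem}\label{th_main}
Let $\mu$ be a finite positive measure on $G$ whose image under $\Ad_i$ has
positive dimension for each $i$. The following are equivalent:

(i) \ \ $\mu$ is strongly continuous;

(ii) \ $\pi(\mu)\in\pi(C^*(G))$ for every continuous unitary representation $\pi$;

(iii) $\mu$ is a Rajchman measure.
\end{theorem}

When $G$ is simple, $\Ad$ is locally bi-Lipschitz, and the hypothesis just says
that $\mu$ has positive dimension.

Clearly (ii) implies (iii). If (iii) holds, then $u\mu$ is Rajchman for every
$u\in A(G)$, and hence for every $u\in L^1(\mu)$. The restriction of $\mu$ to a
coset is therefore Rajchman, so it is zero. This gives (i).

The rest of the section proves that (i) implies (ii). Fix $\pi$. The measures
with $\pi(\mu)\in\pi(C^*(G))$ form a closed, translation invariant subspace.
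By \eqref{eq_loc} and \eqref{eq_lip}, after splitting $\mu$ into countably many
pieces and translating them, we may assume that $\mu$ is a strongly continuous
probability measure carried by $e^\Omega$, and that for some $\kappa\in(0,1)$,
\begin{equation}\label{eq_fro}
\mu(\{e^X: X\in\Omega,\ X_i\in Q\})\leq C(\diam Q)^\kappa
\end{equation}
for every $i$ and every cube $Q\subseteq\g_i$.

If (ii) fails, then $\pi(\mu)$ stays large at a sequence of frequencies
$2^T\to\infty$. We shall show that averages over certain random commutators, of
a size that we can prescribe, then stay large as well. A martingale argument
will produce a vector of frequency $2^T$ that is almost fixed by generic
elements of size $2^{-T}$, which is impossible.

\subsection{Affine subspaces}
Put $\nu=\mu*\check\mu$ and $\omega=\nu^{*(d^2+1)}$. Note that $\nu$ is
strongly continuous and that $\pi(\omega)$ is a power of $\pi(\mu)\pi(\mu)^*$.

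\begin{lemma}\label{l_gen}
(i) If $W$ is an affine subspace of $\End(\g)$ not containing $\Ad(G)$, then
$\omega(\Ad^{-1}W)=0$.

(ii) As $\delta\to0$, we have
$\omega(\{g:|R\Ad(g)Y|\leq\delta\|R\||Y|\})\to0$, uniformly in non-zero
$R\in\End(\g_i)$ and $Y\in\g_i$.

(iii) Let $\xi\in\g^*$ and $Y\in\g$, and suppose that $\xi|_{\g_i}\neq0$ and
$Y_i\neq0$ for some $i$. Then the law of $\xi(\Ad(g)Y)$ under $\omega$ has no
atoms.
\end{lemma}

\begin{proof}
(i) Call $W$ \emph{$k$-charged} if it does not contain $\Ad(G)$ and
$\nu^{*k}(\Ad^{-1}W)>0$. Let $d_k$ be the least dimension of such a subspace,
or $\infty$ if there is none. Two distinct $k$-charged subspaces of dimension
$d_k$ have an intersection that is not $k$-charged, so there are only countably
many of them.

Let $W$ be $(k+1)$-charged. Then $\Ad(g)^{-1}W$ is $k$-charged for all $g$ in a
set of positive $\nu$-measure, so $\dim W\geq d_k$. If equality holds, then
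$\nu$ gives positive mass to a set of the form $\{g:\Ad(g)^{-1}W=W'\}$. This set
is a translate of the stabiliser of $W$. The stabiliser is closed, and it is
proper because $W$ meets $\Ad(G)$ without containing it. This contradicts strong
continuity. Thus $d_{k+1}\geq d_k+1$, and so $d_{d^2+1}=\infty$.

(ii) We may take $\|R\|=|Y|=1$. Since $\Ad(G)Y$ spans $\g_i$, part (i) shows that
the measure in question decreases to $0$ for each $(R,Y)$. It is upper
semicontinuous in $(R,Y)$, so Dini's theorem applies.

(iii) By (i), it suffices to see that $\xi(\Ad(g)Y)$ is not constant. If it were,
differentiation would show that $\xi$ vanishes on $[\g_i,\Ad(g)Y_i]$ for all
$g$, and hence on $[\g_i,\g_i]=\g_i$.
\end{proof}

\subsection{Localisation}

\begin{lemma}\label{l_schur}
If $\|\pi(\mu)P_{\mathbf m}\|\to0$ as $|\mathbf m|\to\infty$, then
$\pi(\mu)\in\pi(C^*(G))$.
\end{lemma}

\begin{proof}
Let $P=\sum_{|\mathbf m|\leq L}P_{\mathbf m}$ and
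$\eta_L=\sup_{|\mathbf m|>L}\|\pi(\mu)P_{\mathbf m}\|$. By \eqref{eq_off} and
Schur's test,
$$\|\pi(\mu)(1-P)\|\leq\sum_{\mathbf k\in\mathbb Z^r}
\min(\eta_L,C2^{-|\mathbf k|}),$$
which tends to $0$ as $L\to\infty$. For fixed $L$, \eqref{eq_sob} gives
$\|(\pi(g)-1)P\|\to0$ as $g\to e$. Hence $\pi(\mu*\psi)\to\pi(\mu)$ in norm as
$\psi$ runs through probability densities with supports shrinking to $e$.
\end{proof}

Assume from now on, for a contradiction, that $|\mathbf m_n|\to\infty$ and
$\inf_n\|\pi(\mu)P_{\mathbf m_n}\|>0$. Fix a free ultrafilter $\cl U$ on
$\mathbb N$. We usually suppress the index $n$. Limits and the symbol $o(1)$
refer to $\cl U$, assertions are made for all $n$ in a member of $\cl U$, and
constants do not depend on $n$. Put
$$T=|\mathbf m_n|,\quad T_i=\max(m_{n,i},\sqrt T),\quad \rho_i=T_i/T,\quad
\cl I=\{i:\lim\rho_i>0\}.$$
Thus $T^{-1/2}\leq\rho_i\leq1$, some $\rho_i$ equals $1$, and $T_i=m_{n,i}$ for
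$i\in\cl I$.

In the ultrapower of $H_\pi$, let $\cl H_0$ consist of the vectors represented
by bounded sequences with
$f_n\in\sum_{|\mathbf k|\leq L}P_{\mathbf m_n+\mathbf k}H_\pi$ for some $L$
independent of $n$. We always use such representatives. Let $\cl H$ be the
closure of $\cl H_0$. All random elements of $G$ below take their values in
compact sets independent of $n$. If $g=g_n$ is such an element, then by
\eqref{eq_off} the sequence $(\E\pi(g_n))$ and its adjoint preserve $\cl H$. We
denote the resulting operator on $\cl H$ by $\Pi(g)$, or by $\Pi(\sigma)$ if
$g$ has law $\sigma$. Operator inequalities pass to $\cl H$. Our assumption
implies that $\Pi(\mu)\neq0$.

Let $f\in\cl H_0$, and let $v$ be an average of vectors $\pi(g)f_n$ with $g$ in
a fixed compact set. By \eqref{eq_sob},
\begin{equation}\label{eq_small}
\|\pi(e^X)v-v\|\leq C\sum_i2^{T_i}|X_i|,\qquad X\in\g.
\end{equation}
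Combining this with \eqref{eq_bch}, we obtain, uniformly,
\begin{equation}\label{eq_comm}
\pi(e^X)\pi(e^Y)v=\pi(e^{X+Y})v+o(1)\quad\text{if }
|X_i|,|Y_i|\leq C2^{-2T_i/3}\text{ for all } i.
\end{equation}
For $Y\in\g$ write $\tilde Y=\sum_i2^{-T_i}Y_i$ and $U(Y)=\Pi(e^{\tilde Y})$.
By \eqref{eq_small} and \eqref{eq_comm}, $U$ is a continuous unitary
representation of the additive group $\g$ on $\cl H$. So each $f\in\cl H$ has a
spectral measure $\sigma_f$ on $\g^*$, with
$(U(Y)f,f)=\int e^{\mathrm i\xi(Y)}d\sigma_f(\xi)$.

\begin{lemma}\label{l_spec}
If $i\in\cl I$ and $f\in\cl H$, then $\xi|_{\g_i}\neq0$ for $\sigma_f$-almost
every $\xi$.
\end{lemma}

\begin{proof}
It suffices to show that every $f\in\cl H_0$ is orthogonal to the vectors fixed
by $U(\g_i)$. The sequence $h_n=2^{2T_i}D_i^{-2}f_n$ defines $h\in\cl H_0$, and
$$f_n=-\sum_kd\pi(\tilde Y_{ik})^2h_n+o(1).$$
By \eqref{eq_nel}, the vectors $d\pi(\tilde Y_{ik})^4h_n$ are bounded. The
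inequality $|2-2\cos\theta-\theta^2|\leq\theta^4$ and the spectral theorem give
$$f=\lim_{t\to0}t^{-2}\sum_k\big(2-U(tY_{ik})-U(-tY_{ik})\big)h,$$
and the claim follows.
\end{proof}

\subsection{Trees}
Since $\Pi(\omega)$ is a power of $\Pi(\mu)\Pi(\mu)^*$, we have
$\Pi(\omega)\Pi(\mu)\neq0$. Choose unit vectors $f_n,h_n$, representing
elements of $\cl H$, and $\eta>0$, such that
$\mathrm{Re}\,(\pi(\omega)\pi(\mu)f_n,h_n)\geq2\eta$. The set
$$A=\{x\in e^\Omega:\mathrm{Re}\,(\pi(\omega)\pi(x)f_n,h_n)\geq\eta\}$$
has $\mu(A)\geq\eta$. Moreover,
\begin{equation}\label{eq_any}
\Pi(\omega)\Pi(\tau)\neq0\quad\text{for every probability measure $\tau=\tau_n$
on } A.
\end{equation}
We may therefore pass to a very small subset of $A$ at no cost.

\begin{lemma}\label{l_tree}
There is $c\in(0,1)$ with the following property. Let $\varepsilon\in(0,1)$ be
fixed and $S=\varepsilon T$. Then there are $p\in\cl I$, integers
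$0\leq t_1<\dots<t_N\leq S$, a set $\cl L$ of at least $cS$ integers in
$[N/4,N/2]$, and points $x_\alpha\in A$, $\alpha\in\{0,1\}^N$, such that:

(a) if $\alpha$ and $\alpha'$ first differ in the $j$th place and
$Z=\log x_\alpha-\log x_{\alpha'}$, then $|Z_i|\leq C2^{-\rho_it_j}$ for all
$i$, and $|Z_p|\geq C^{-1}2^{-\rho_pt_j}$;

(b) $t_{j+l}-t_j\leq Cl$ whenever $j\in\cl L$ and $0\leq l\leq N-j$.
\end{lemma}

\begin{proof}
Fix an integer $a$ with $2^d(r+1)\leq2^{\kappa a/4}$, and let
$M=\lfloor S/a\rfloor$. A \emph{box of generation $k$} is a product over $i$ of
dyadic cubes in $\g_i$ of side $2^{-\lfloor\rho_iak\rfloor}$. A box has at most
$2^{ad}$ children. Call a box of generation $M$ a \emph{leaf} if it meets
$\log A$. By \eqref{eq_fro}, applied to an index with $\rho_i=1$, there are at
least $C^{-1}2^{\kappa aM}$ leaves.

By the pigeonhole principle we retain a proportion at least $2^{-dM-o(S)}$ of
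the leaves so that all of them have the same ancestor of generation $0$, the
same projection to $\g_i$ for each $i\notin\cl I$, and, for each $k$, the same
parities of the integer coordinates of their ancestor of generation $k$. From
now on we consider only boxes that contain retained leaves.

For $k=M-1,\dots,0$ in turn, do the following. Give a box of generation $k$
type $0$ if it has just one child. Otherwise give it a type $i\in\cl I$ such
that two of its children have different projections to $\g_i$. Then retain only
the leaves below boxes of the type that accounts for the most leaves. This
deletes whole boxes of generation $k$, so it does not affect the types already
assigned to the surviving boxes.

In the end at least $2^{\kappa aM/2}$ leaves remain, and the type of a box
depends only on its generation. So at least $\kappa M/(2d)$ generations have
non-zero type. Hence some $p\in\cl I$ is the type of generations
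$k_1<\dots<k_N$, where $N\geq c_1S$ and $c_1=\kappa/(4adr)$. Put $t_j=ak_j$.
Starting from generation $0$, select two children with different projections to
$\g_p$ at the generations $k_j$, and one child at the others. Choose
$\log x_\alpha\in\log A$ in each of the resulting $2^N$ leaves. Distinct dyadic
cubes of the same size and parities are at least one side length apart, and (a)
follows.

Call $j$ bad if $t_{j+l}-t_j>8l/c_1$ for some $l\geq1$. Working from left to
right, we can cover the bad indices by disjoint intervals $[j,j+l)$ that satisfy
this inequality. So there are at most $c_1S/8\leq N/8$ of them. Let $\cl L$
consist of the other indices in $[N/4,N/2]$, and take $c=c_1/9$.
\end{proof}

\begin{lemma}\label{l_add}
Let $0<c<1$, let $k_0>2/c$ be an integer, and let $\Lambda$ be a set of at least
$cS$ integers in $[1,S]$. If $u_0\geq k_0S$, then $[u_0,u_0+k_0]$ contains a sum
of at most $k_0+(u_0+k_0)/(cS)$ elements of $\Lambda$, repetitions being allowed.
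\end{lemma}

\begin{proof}
Let $b=\max\Lambda\geq cS$. The image $F$ of $\Lambda$ in
$\mathbb Z/b\mathbb Z$ contains $0$ and has at least $cb$ elements. Let $\Sigma$
be the stabiliser of the $k_0$-fold sumset $k_0F$. Kneser's theorem
\cite[Chapter 4]{nat} states that $|k_0F|\geq k_0|F+\Sigma|-(k_0-1)|\Sigma|$.
If $F\not\subseteq\Sigma$, then $|F+\Sigma|\geq2|\Sigma|$, and the right hand
side is at least $k_0cb/2>b$, which is absurd. So $F\subseteq\Sigma$ and
$k_0F=\Sigma$, a subgroup of index $q\leq1/c$.

Take a multiple $u$ of $q$ in $[u_0,u_0+q)$. It is congruent modulo $b$ to a sum
of $k_0$ elements of $\Lambda$, and that sum is at most $k_0S\leq u$. Add the
required number of copies of $b$.
\end{proof}

We now fix $c$ as in Lemma \ref{l_tree}, an integer $k_0>2/c$, and
$\varepsilon=1/(3k_0)$. We fix the objects supplied by Lemma \ref{l_tree}, and
put $\Lambda=\{t_j:j\in\cl L\}$.

\subsection{Commutators}

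\begin{definition}
A random element $X$ of $\g$, or of $\bigoplus_i\End(\g_i)$, has \emph{order}
$u=u_n$ if $|X_i|\leq C2^{-\rho_iu}$ surely for all $i$, and
$$\lim_{\delta\to0}\ \lim_{\cl U}\ \mathbb P\big(|X_p|\leq\delta2^{-\rho_pu}\big)=0.$$
For operators, $|\cdot|$ means the operator norm.
\end{definition}

Multiplication by $\Ad(g)$, with $g$ any random element of a fixed compact set,
does not change the order. Lemma \ref{l_gen}(ii) gives the following rule:
\begin{equation}\label{eq_rule}
\parbox{0.82\textwidth}{if the operator $R$ has order $t$, the vector $X$ has
order $u$, and $w$ has law $\omega$ and is independent of $(R,X)$, then
$R\Ad(w)X$ has order $t+u$.}
\end{equation}
The orders $u$ that occur will be at least $\min\Lambda\geq N/4-1$. Hence
$\rho_iu\to\infty$ for every $i$, and \eqref{eq_lip} applies to elements of
these orders.

A \emph{$j$-pair} is a pair $(\alpha,\alpha')$ of uniformly distributed elements
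of $\{0,1\}^N$ that agree in the first $j-1$ places and are otherwise
independent. They first differ in place $j+l$ with probability $2^{-l-1}$. So by
Lemma \ref{l_tree} and \eqref{eq_lip}, if $j\in\cl L$, then
\begin{equation}\label{eq_pair}
\log(x_\alpha^{-1}x_{\alpha'})\quad\text{and}\quad
\Ad(x_{\alpha'})-\Ad(x_\alpha)\quad\text{have order } t_j.
\end{equation}

Let $\tau$ be the law of $x_\alpha$ for uniform $\alpha$. Consider
\begin{equation}\label{eq_y}
y=w\,x_\alpha\,z,\qquad z=x^{-1}w',
\end{equation}
where $w,\alpha,x,w'$ are independent, $w$ and $w'$ have law $\omega$, and $x$
has law $\tau$. By \eqref{eq_any}, the operator
$$\Theta=\Pi(y)=\Pi(\omega)\Pi(\tau)\Pi(\tau)^*\Pi(\omega)$$
is positive and non-zero.

We need two forms of the Cauchy--Schwarz inequality. If $g$ and $g'$ are
independent and identically distributed conditionally on a $\sigma$-algebra
$\cl F$, and $V=\E(\pi(g)\mid\cl F)$, then
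\begin{equation}\label{eq_cs1}
\E\pi(g^{-1}g')=\E(V^*V)\geq(\E\pi(g))^*\,\E\pi(g).
\end{equation}
If $g$ is independent of $y$ and $\E\pi(g)\geq0$, then
\begin{equation}\label{eq_cs2}
\E\pi(ygy^{-1})\geq\E\pi(y)\,\E\pi(g)\,\E\pi(y)^*\geq0.
\end{equation}
Note also that, since $\Theta$ and $\Theta^2$ have the same closed range,
\begin{equation}\label{eq_ker}
B\Theta\neq0\iff\Theta B\Theta\neq0\iff\Theta^2B\Theta^2\neq0
\end{equation}
for every positive operator $B$ on $\cl H$.

\begin{proposition}\label{p_comm}
Let $k\geq1$ be independent of $n$, and let $u$ be a sum of $k$ elements of
$\Lambda$. Then there is a random $X\in\g$ of order $u$ such that
$\E\pi(e^X)\geq0$ and $\Pi(e^X)\Theta\neq0$.
\end{proposition}

\begin{proof}
We use induction on $k$. Given $j\in\cl L$, take a $j$-pair $(\alpha,\alpha')$
independent of $w,x,w'$, and put $y=wx_\alpha z$ and $y'=wx_{\alpha'}z$. These
are independent and identically distributed given $w$, $z$ and the first $j-1$
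places of $\alpha$.

For $u=t_j$, define $X$ by $e^X=y^{-1}y'=z^{-1}x_\alpha^{-1}x_{\alpha'}z$. It has
order $t_j$ by \eqref{eq_pair}. By \eqref{eq_cs1}, $\E\pi(e^X)\geq0$ and
$\Pi(e^X)\geq\Theta^2$, so $\Pi(e^X)\Theta\neq0$.

Now suppose that $X$ works for $u$, and take it independent of the variables
above. We construct $X'$ for $u+t_j$. Put $g=ye^Xy^{-1}$,
$g'=y'e^X(y')^{-1}$ and $e^{X'}=g^{-1}g'$. We have
$$\Ad(y')X-\Ad(y)X=
\Ad(w)\big(\Ad(x_{\alpha'})-\Ad(x_\alpha)\big)\Ad(x^{-1})\Ad(w')X.$$
This has order $u+t_j$ by \eqref{eq_pair} and \eqref{eq_rule}, and hence so does
$X'$, by \eqref{eq_lip}.

By \eqref{eq_cs2}, $\Pi(g)\geq\Theta\Pi(e^X)\Theta\geq0$. Therefore
$\Theta\Pi(g)\Theta\geq\Theta^2\Pi(e^X)\Theta^2$, and \eqref{eq_ker} gives
$\Pi(g)\Theta\neq0$. Apply \eqref{eq_cs1}, conditioning on $X$ as well. We get
$\E\pi(e^{X'})\geq0$ and $\Pi(e^{X'})\geq\Pi(g)^2$. Thus
$\Theta\Pi(e^{X'})\Theta\geq\Theta\Pi(g)^2\Theta\neq0$.
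\end{proof}

\subsection{End of the proof}

\begin{proof}[Proof of Theorem \ref{th_main}, (i)$\Rightarrow$(ii)]
By counting pairs, some integer $s\leq2S$ has at least $c^2S/2$ representations
$s=t_h+t_j$ with $h,j\in\cl L$. We have $T-s\geq2T/3\geq k_0S$. By Lemma
\ref{l_add}, there is a sum $u$ of boundedly many elements of $\Lambda$ with
$$T\leq s+u\leq T+k_0.$$
The number of summands is constant on a member of $\cl U$, so Proposition
\ref{p_comm} provides an element $X$ of order $u$. As $u\geq2T/3$, estimate
\eqref{eq_comm} applies to all the elements of $\g$ that are exponentiated below.

Let $y_1=w_1x_\alpha z_1$ and $y_2=w_2x_\beta z_2$ be copies of \eqref{eq_y},
independent of each other and of $X$. Put
$$\Phi(\alpha,\beta)=\Ad(y_1y_2)X,$$
suppressing the other variables. Two applications of \eqref{eq_cs2} give
$\Pi(e^\Phi)\geq\Theta^2\Pi(e^X)\Theta^2\neq0$. Hence there is $f\in\cl H_0$,
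with $\|f_n\|\leq1$, such that
\begin{equation}\label{eq_pos}
\lim\|\E\pi(e^\Phi)f_n\|>0.
\end{equation}

\emph{Step 1: choice of scales.}
Let $v_j(\alpha,\beta)$ be the average of $\pi(e^{\Phi(\alpha,\gamma)})f_n$ over
all $\gamma$ that agree with $\beta$ in the first $j-1$ places. This is a
martingale in $j$, bounded by $1$. Let $l=\lceil T^{3/4}\rceil$, so that
$l\leq N/2$. Orthogonality of the increments gives
$\sum_{j\in\cl L}\E\|v_{j+l}-v_j\|^2\leq l$. We can therefore choose
$h,j\in\cl L$ with $t_h+t_j=s$ and
\begin{equation}\label{eq_mart}
\E\|v_{j+l}-v_j\|^2\leq2l/(c^2S)=o(1).
\end{equation}
Extend $\alpha$ to an $h$-pair $(\alpha,\alpha')$ and $\beta$ to a $j$-pair
$(\beta,\beta')$, independently of each other and of the remaining variables.
Put $v=v_j(\alpha,\beta)$.

\emph{Step 2: almost invariance.}
Let $\Delta(\gamma)=\Phi(\alpha',\gamma)-\Phi(\alpha,\gamma)$. If $\gamma$
agrees with $\beta$ in the first $j+l-1$ places, then Lemma \ref{l_tree}(a)
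gives
$$|(\Delta(\gamma)-\Delta(\beta))_i|\leq C2^{-\rho_i(t_h+t_{j+l}+u)}
\leq C2^{-T_i-T^{1/4}}.$$
By \eqref{eq_small} and \eqref{eq_comm}, it follows that
$$\pi(e^{\Phi(\alpha',\gamma)})f_n=
\pi(e^{\Delta(\beta)})\pi(e^{\Phi(\alpha,\gamma)})f_n+o(1)$$
uniformly. Averaging over $\gamma$, we get
$v_{j+l}(\alpha',\beta)=\pi(e^{\Delta(\beta)})v_{j+l}(\alpha,\beta)+o(1)$.
Then \eqref{eq_mart} gives
$$\E\|v_j(\alpha',\beta)-\pi(e^{\Delta(\beta)})v_j(\alpha,\beta)\|^2=o(1).$$
The same holds with $\beta'$ in place of $\beta$, and
$v_j(\cdot,\beta')=v_j(\cdot,\beta)$. Comparing the two and using
\eqref{eq_comm}, we obtain
\begin{equation}\label{eq_inv}
\E\|\pi(e^Q)v-v\|^2=o(1),\qquad\text{where } Q=\Delta(\beta')-\Delta(\beta).
\end{equation}
Explicitly, writing $z_2=x^{-1}w'$, we have
$Q=\Ad(w_1)R_1\Ad(w_2)R_2\Ad(w')X$, where
$$R_1=(\Ad(x_{\alpha'})-\Ad(x_\alpha))\Ad(z_1),\qquad
R_2=(\Ad(x_{\beta'})-\Ad(x_\beta))\Ad(x^{-1}).$$
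By \eqref{eq_pair} and two applications of \eqref{eq_rule},
$Q=\Ad(w_1)\tilde Y$, where $\tilde Y$ has order $T$ and is independent of
$w_1$. Thus $Y$ is bounded, and its law converges along $\cl U$ to a probability
measure $\vartheta$ on $\g$ with $\vartheta(\{Y:Y_p=0\})=0$.

\emph{Step 3: the contradiction.}
Fix $K\in\mathbb N$, and let $M_K=K^{-1}\sum_{k=0}^{K-1}\pi(e^{kQ})$. By
\eqref{eq_inv}, $\E\|M_Kv-v\|^2=o(1)$. By \eqref{eq_comm},
$$M_K\pi(e^{\Phi(\alpha,\gamma)})f_n=\pi(e^{\Phi(\alpha,\gamma)})M_Kf_n+o(1)$$
uniformly in $\gamma$, so $\|M_Kv\|\leq\|M_Kf_n\|+o(1)$. Consequently,
$$\lim\|\E\pi(e^\Phi)f_n\|^2\leq\lim\E\|v\|^2\leq\lim\E\|M_Kf_n\|^2.$$
By \eqref{eq_lip} and \eqref{eq_small}, the maps $Y\mapsto\pi(e^{\tilde Y})f_n$
are equicontinuous on bounded sets. The last limit therefore equals
$$\iiint\Big|\frac1K\sum_{k=0}^{K-1}e^{\mathrm ik\xi(\Ad(w)Y)}\Big|^2
d\omega(w)\,d\vartheta(Y)\,d\sigma_f(\xi).$$
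Since $p\in\cl I$, Lemmas \ref{l_spec} and \ref{l_gen}(iii) show that
$\xi(\Ad(w)Y)\notin2\pi\mathbb Z$ almost everywhere. The integral thus tends to
$0$ as $K\to\infty$, contradicting \eqref{eq_pos}. Hence
$\|\pi(\mu)P_{\mathbf m}\|\to0$, and Lemma \ref{l_schur} completes the proof.
\end{proof}

\section{Applications}\label{s_app}

\subsection{Sets of uniqueness}
Suppose that $G$ is simple. For subspaces $\mathfrak a,\mathfrak b\subseteq\g$
with $0<\dim\mathfrak a=\dim\mathfrak b<d$, let
$$L(\mathfrak a,\mathfrak b)=\{R\in\End(\g):R\mathfrak a\subseteq\mathfrak b\},$$
and let $\cl V$ be the family of the sets $\Ad^{-1}L(\mathfrak a,\mathfrak b)$.
As $\Ad$ is irreducible, each non-empty member of $\cl V$ is a coset.
Conversely, every point lies in a member of $\cl V$, and so does every coset of
a non-discrete subgroup (take $\mathfrak a$ to be its Lie algebra). Discrete
subgroups are countable. Hence $\mu$ is strongly continuous if and only if
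$$\Psi(\mu):=\sup_{V\in\cl V}\mu(V)=0.$$
Since Grassmannians are compact, $\Psi$ is upper semicontinuous in the weak*
topology on the probability measures on any compact set.

\begin{theorem}\label{th_sets}
Let $G$ be simple and $E\subseteq G$ be closed.

(i) \ If $E$ is a set of uniqueness, or just a $U_0$-set, then $E$ is covered by
countably many cosets and a set of Hausdorff dimension zero.

(ii) If $E$ is covered by countably many cosets, then it is a set of uniqueness.
\end{theorem}

\begin{proof}
(i) We may assume that $E$ is compact. Suppose that it has no such cover. We
shall find a strongly continuous probability measure of positive dimension on
$E$, so that $E$ is an $M_0$-set by Theorem \ref{th_main}.

For $k\in\mathbb N$ and a countable family $\cl C\subseteq\cl V$, consider the
probability measures on $E$ that vanish on the members of $\cl C$ and give mass
at most $k\delta^{1/k}$ to every open ball of radius $\delta$. Let
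$\cl P_k(\cl C)$ be the weak* closure of this set. It is compact and convex, it
consists of measures of positive dimension, and it decreases as $\cl C$
increases. By Frostman's lemma, for each $\cl C$ some $\cl P_k(\cl C)$ is
non-empty. Countable unions of countable families are countable, so a single
$k$ works for all $\cl C$. For the same reason, and by second countability, one
of the sets $\cl P_k(\cl C)$ is contained in all the others. Call it $\cl P$.
Then, for every countable $\cl C$, the measures vanishing on the members of
$\cl C$ are dense in $\cl P$.

By Baire's theorem, it suffices to show that for each $\delta>0$ the open set
$\{\Psi<\delta\}$ meets every non-empty, convex, relatively open
$\cl O\subseteq\cl P$. Call a linear subspace $W\subseteq\End(\g)$ an
\emph{atom} of $\mu$ if it is minimal subject to $\mu(\Ad^{-1}W)>0$. Distinct
atoms have null intersection, so there are countably many. We can therefore
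choose $\mu_1,\mu_2,\ldots\in\cl O$ so that $\mu_{j+1}(\Ad^{-1}W)=0$ whenever
$W$ is a finite sum of atoms of $\mu_1,\dots,\mu_j$ that is contained in some
$L(\mathfrak a,\mathfrak b)$.

If $\Ad^{-1}L(\mathfrak a,\mathfrak b)$ has positive mass for several of the
$\mu_j$, then $L(\mathfrak a,\mathfrak b)$ contains an atom of each of them, and
none of these atoms lies in the sum of the earlier ones. So there are at most
$d^2$ such $j$. The average of $\mu_1,\dots,\mu_q$ thus belongs to $\cl O$ and
satisfies $\Psi\leq d^2/q$.

(ii) This is the classical localisation argument. Suppose that
$0\neq a\in C_r^*(G)$ is supported in $E$. By Baire's theorem, there is an open
set $O$ such that $O\cap\supp a$ is non-empty and lies in one coset. Choose
$u\in A(G)$ supported in $O$ and non-zero at a point of $\supp a$. Then
$u\cdot a$ is a non-zero element of $C_r^*(G)$ supported in that coset, which is
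impossible.
\end{proof}

In \cite{tt}, a closed ideal $J\subseteq A(G)$ is called an \emph{ideal of
uniqueness} if $J^\perp\cap C_r^*(G)=\{0\}$. By \cite[Corollary 3.5]{tt}, this
holds if and only if the weak* closed $L^\infty(G)$-bimodule
$\mathrm{Bim}(J^\perp)$ generated by $J^\perp$ contains no non-zero compact
operator.

\begin{corollary}
Let $G$ be simple and $J\subseteq A(G)$ be a closed ideal. If $J$ is an ideal of
uniqueness or, equivalently, if $\mathrm{Bim}(J^\perp)$ contains no non-zero
compact operator, then the null set of $J$ is covered by countably many cosets
and a set of dimension zero.
\end{corollary}

\begin{proof}
Measures on the null set annihilate $J$, so the null set is a $U_0$-set.
\end{proof}

The next corollary shows that the distinction drawn by the Salem--Zygmund
theorem disappears for Cantor sets on curves in a simple group.

\begin{corollary}
Let $G$ be simple, $\gamma:(0,1)\to G$ be real analytic, and $F\subseteq(0,1)$
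be a compact set of positive Hausdorff dimension. Then $\gamma(F)$ is a set of
uniqueness if the image of $\gamma$ lies in a coset, and is an $M_0$-set
otherwise.
\end{corollary}

\begin{proof}
The first assertion is clear. Cosets are closed analytic submanifolds, so in the
second case each of them meets $\gamma(F)$ in a finite set. Also, $\gamma$ is not
constant, so it is locally bi-Lipschitz off a discrete set, and $\gamma(F)$ has
positive dimension. Apply Theorem \ref{th_sets}(i).
\end{proof}

\begin{corollary}\label{c_dim}
Let $G$ be semisimple, and let $d_0$ be the largest dimension of a proper closed
subgroup. Every closed set of Hausdorff dimension greater than $d_0$ is an
$M_0$-set. Consequently, the largest Hausdorff dimension of a set of uniqueness
in $G$ is $d_0$.
\end{corollary}

\begin{proof}
By Frostman's lemma, such a set carries a probability measure $\mu$ that
vanishes on all Borel sets of dimension at most $d_0$. In particular, $\mu$ is
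strongly continuous. If $Z\subseteq\End(\g_i)$ has dimension zero, then by
\eqref{eq_lip} the dimension of $\Ad_i^{-1}Z$ is at most
$d-\dim\g_i=\dim\ker\Ad_i\leq d_0$. So Theorem \ref{th_main} applies. The bound is
attained by a subgroup.
\end{proof}

For example, the largest dimension is $1$ in $SU(2)$ and $2$ in
$SL_2(\mathbb R)$.

\subsection{Spectral gap}
In this subsection $G$ is compact and simple. A probability measure $\mu$ is
\emph{adapted} if its support generates a dense subgroup. It has a
\emph{spectral gap} if $\lambda(\mu)$ has spectral radius less than $1$ on the
space $L^2_0(G)$ of functions of mean zero. It is conjectured in \cite{bds} that
every adapted measure has a spectral gap, and this is proved there for measures
supported on elements with algebraic entries.

\begin{theorem}\label{th_gap}
An adapted probability measure that is not carried by a set of Hausdorff
dimension zero has a spectral gap.
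\end{theorem}

\begin{proof}
Removing from $\mu$ a Borel set of dimension zero of largest possible mass, we
obtain a non-zero measure $\mu_0\leq\mu$ of positive dimension. Let
$W\subseteq\End(\g)$ be an affine subspace of least dimension with
$\mu_0(\Ad^{-1}W)>0$, and let $\mu_1$ be the restriction of $\mu_0$ to
$\Ad^{-1}W$. For $\mathbf g=(g_1,\dots,g_k)\in G^k$, let $W_{\mathbf g}$ be the
affine hull of $W\Ad(g_1)W\cdots\Ad(g_k)W$, and put
$$\sigma_{\mathbf g}=\mu_1*\delta_{g_1}*\mu_1*\dots*\delta_{g_k}*\mu_1.$$
The image of $\mu_1$ under $\Ad$ vanishes on proper affine subspaces of $W$. By
Fubini's theorem, a non-zero function on $W^{k+1}$ that is affine in each
variable is therefore non-zero almost everywhere for the product of these
images. Hence $\sigma_{\mathbf g}(\Ad^{-1}W')=0$ for every affine subspace $W'$
not containing $W_{\mathbf g}$.

Choose $k$ and $\mathbf g$ to maximise $\dim W_{\mathbf g}$. Then
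$W_{\mathbf g}\Ad(gx)=W_{(\mathbf g,g)}$ for all $g\in G$ and
$x\in\supp\mu_1$. So $W_{\mathbf g}$ is stable under right multiplication by
$\Ad(gxy^{-1}g^{-1})$ for $x,y\in\supp\mu_1$. Since $\mu_1$ has no point masses,
some $xy^{-1}$ is not central, and its conjugates generate a dense subgroup of
$G$. Thus $W_{\mathbf g}\supseteq\Ad(G)$. The dimension of $W_{\mathbf g}$ is
lower semicontinuous in $\mathbf g$, so this inclusion holds on a non-empty open
set $O_1\times\dots\times O_k$. On that set, $\Psi(\sigma_{\mathbf g})=0$.

By compactness, the semigroup generated by $\supp\mu$ is dense. So for each $j$,
some convolution power of $\mu$ has a non-zero restriction $\nu_j$ to $O_j$. The
non-zero measure $\sigma=\mu_1*\nu_1*\mu_1*\dots*\nu_k*\mu_1$ is strongly
continuous, has positive dimension, and is dominated by some $\mu^{*m}$. By
Theorem \ref{th_main}, $\lambda(\sigma)$ is compact. Since
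$\|\lambda(\mu)^m-\lambda(\sigma)\|<1$, the essential spectral radius of
$\lambda(\mu)$ is less than $1$.

If there were no spectral gap, $\lambda(\mu)$ would thus have an eigenvector
$f\in L^2_0(G)$ with a unimodular eigenvalue $\zeta$. Then $\lambda_gf=\zeta f$
for $g\in\supp\mu$, so $f$ spans a one-dimensional representation of $G$. This
representation is trivial, which forces $f=0$.
\end{proof}

Finally, we show that the spectral gap conjecture stands in the way of removing
the condition on dimension from Theorem \ref{th_main}, or the exceptional set
from Theorem \ref{th_sets}(i).

\begin{proposition}\label{p_sharp}
If some adapted probability measure on $G$ has no spectral gap, then some
compact $U_0$-set carries a non-zero strongly continuous measure.
\end{proposition}

\begin{proof}
Let $\mu$ be such a measure. Then $\lambda(\mu)$ has a unimodular approximate
eigenvalue $\zeta$ on $L^2_0(G)$. Passing to a subsequence, we find unit vectors
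$f_n\in L_0^2(G)$ with $\lambda_gf_n-\zeta f_n\to0$ for $\mu$-almost every $g$.
These $g$ generate a dense subgroup. Its commutator subgroup $\Gamma$ is again
dense, and $\lambda_gf_n-f_n\to0$ for $g\in\Gamma$. Every weak cluster point of
$(f_n)$ is $\Gamma$-invariant, so $f_n\to0$ weakly.

Put $\varphi_n(g)=(\lambda_gf_n,f_n)$. For each $k$, the probability measures
$\nu$ with $\mathrm{Re}\int\varphi_n\,d\nu>1-1/k$ for some $n\geq k$ form an
open set. This set is dense, as it contains the finitely supported probability
measures on $\Gamma$. The sets $\{\Psi<1/k\}$ are also open and dense, as they
contain the absolutely continuous probability measures. By Baire's theorem,
there is a strongly continuous $\nu$ such that $\varphi_n\to1$ in $L^1(\nu)$
along a subsequence. By Egorov's theorem, a further subsequence converges
uniformly on a compact set $E$ with $\nu(E)>0$.

If $\theta$ is a Rajchman measure on $E$ and $u\in A(G)$, then
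$\lambda(u\theta)$ is compact. Along our subsequence,
$\int u\,d\theta=\lim(\lambda(u\theta)f_n,f_n)=0$. Hence $\theta=0$, and $E$ is a
$U_0$-set.
\end{proof}

\end{document}
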